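\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\fX{\mathfrak X}\def\fA{\mathfrak A}\def\fF{\mathfrak F}
\def\fG{\mathfrak G}\def\fH{\mathfrak H}\def\fN{\mathfrak N}\def\fP{\mathfrak P}
\def\bK{\mathbf K}\def\pr{\mathrm{pr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{ques}{Question}
\newtheorem{rmk}[thm]{Remark}

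\begin{document}
\title[Formal schemes with nef anticanonical divisor]{Albanese morphisms of smooth proper formal schemes with nef anticanonical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove non-archimedean analogues of the theorems of Calabi and Cao on Albanese morphisms. Consider a smooth proper formal scheme over a complete discrete valuation ring with algebraically closed residue field of characteristic $p>0$. If the anticanonical divisor of the special fiber is nef, then the Albanese morphism is a homogeneous fiber bundle. If the canonical divisor is numerically trivial, then this bundle becomes a product after an isogeny. The generic fiber need not be algebraic, and the special fiber need not be projective. In particular, the weak Beauville--Bogomolov decomposition holds for $p$-adic $K$-trivial manifolds with good reduction, and for smooth proper $K$-trivial varieties in characteristic $p$.
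\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Over the complex numbers, the Albanese map of a compact K\"ahler manifold with $c_1=0$ becomes a product after an isogeny of the Albanese torus. This theorem goes back to Calabi \cite{Cal57} and is often called the weak Beauville--Bogomolov decomposition; see \cite{Bea83}, and \cite{Kaw85} for singular projective varieties. When $-K_X$ is only nef, Demailly, Peternell and Schneider \cite{DPS96} conjectured that the Albanese map is locally trivial, and Cao \cite{Cao19} proved this for projective manifolds. Primary Kodaira surfaces show that Calabi's theorem fails without the K\"ahler condition.

In positive characteristic, Albanese fibers may be singular, as Bombieri and Mumford found for surfaces \cite{BM76,BM77}, or even non-reduced. Patakfalvi and Zdanowicz \cite{PZ19} obtained the decomposition for weakly ordinary varieties, and Ejiri \cite{Eji23} obtained it when the fibers have mild singularities. Ejiri and Patakfalvi \cite{EP23} proved that the Albanese morphism is surjective when $-K_X$ is nef. Chen, Wang and Zhang \cite{CWZ24} described irregular $K$-trivial threefolds, and asked in their Question~1 whether the splitting holds in general. Recently Fan and Zhang \cite{FZ26} answered this question for strongly $F$-regular projective varieties, and proved the analogue of Cao's theorem for them. All these results use an ample line bundle.

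Non-archimedean geometry has many $K$-trivial manifolds that carry no ample line bundle, for instance the non-algebraizable deformations of the varieties above. Hansen and Li \cite{HL20} proposed projective reduction as a substitute for the K\"ahler condition. But Petrov \cite{Pet21} showed that Hodge symmetry can fail even when the reduction is smooth and projective. Moreover, a $K$-trivial manifold with good reduction need not have a projective deformation in characteristic zero with the same reduction (Example~\ref{ex:rigid}). This leads to the following question.

\begin{ques}
Do the theorems of Calabi and Cao hold for smooth proper rigid analytic spaces with good reduction?
\end{ques}

We give an affirmative answer, with no projectivity assumption on either fiber. Let $R$ be a complete discrete valuation ring, of mixed or equal characteristic, whose residue field $k$ is algebraically closed of characteristic $p>0$.

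\begin{thm}[{= Theorem~\ref{thm:formal}}]\label{thm:main}
Let $\fX$ be a smooth proper formal scheme over $R$ with connected special fiber $X$. Assume that $-K_X$ is nef. Then there are a formal abelian scheme $\fA$ and a flat morphism $f\colon\fX\to\fA$, whose reduction is the Albanese morphism of $X$ followed by an isogeny, with the following properties. Put $\fF=f^{-1}(0)$.
\begin{itemize}
\item[\rm(A)] There are a smooth formal group scheme $\fG$ acting on $\fX$ and a faithfully flat homomorphism $\varphi\colon\fG\to\fA$ such that $f(gx)=\varphi(g)+f(x)$. In particular,
\[
\fX\times_{\fA}\fG\cong\fG\times\fF .
\]
\item[\rm(B)] If $K_X\equiv0$, then $\fG$ is a formal abelian scheme and $\varphi$ is an isogeny. Thus $\fX\cong(\fG\times\fF)/\ker\varphi$, where the finite flat group scheme $\ker\varphi$ acts diagonally.
\end{itemize}
\end{thm}

The proof has three parts.
\begin{itemize}
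\item We first construct automorphisms of the special fiber (Theorem~\ref{thm:aut}). We twist a big line bundle by a curve in $\Pic^0(X)$ and filter its sections by slopes. The section ring is not known to be finitely generated. Still, the Frobenius trace forces the sections of an ample bundle on a projective modification into the part of maximal slope. This gives a family of birational self-maps, and we show that they are regular.
\item The automorphisms we need form a $p$-divisible group, while the obstructions to lifting them are killed by $p$. So they lift to $\fX$ (Proposition~\ref{prop:lift}).
\item Finally, N\'eron models turn these individual lifts into an action of a smooth formal group.
\end{itemize}

\begin{rmk}
(1) The idea of varying the polarization over $\Pic^0(X)$, with $X$ kept fixed, is taken from \cite{FZ26}. The use of the Frobenius trace to obtain positivity follows \cite{Pat14,PZ19,Eji23}, and the passage from numerical flatness to isotriviality follows \cite{Cao19,PZ19}. The lifting argument is a form of Drinfeld's rigidity lemma \cite{Kat81}.

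(2) We treat good reduction only, and we do not decompose the fiber $\fF$ further. The effectivity questions of \cite{CWZ24} are not addressed here.
\end{rmk}

\subsection{$K$-trivial rigid analytic spaces}
In mixed characteristic, the theorem takes its classical form on the generic fiber $\fX_\eta$. Note that if the canonical bundle of $\fX_\eta$ is torsion, then $K_X\equiv0$.

\begin{cor}[see Section~\ref{sec:rigid}]\label{cor:rigid}
Assume that $R$ has characteristic zero and that $K_X\equiv0$. Let $d=\dim X$.
\begin{itemize}
\item[\rm(1)] There is a finite \'etale cover $A'\times F\to\fX_\eta$, where $A'$ is an abeloid variety of dimension $h^1(\fX_\eta,\cO)$ and $F$ is smooth and proper.
\item[\rm(2)] We have $h^0(\fX_\eta,T)=h^1(\fX_\eta,\cO)$, and nonzero vector fields on $\fX_\eta$ vanish nowhere. If the canonical bundle of $\fX_\eta$ is trivial, then $h^0(\fX_\eta,\Omega^{d-1})=h^{d-1}(\fX_\eta,\cO)$.
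\item[\rm(3)] If $d=3$ and $X$ is projective, then either $\dim A'>0$, or $\fX_\eta$ is a projective threefold with trivial canonical bundle and $h^1(\cO)=h^2(\cO)=0$.
\end{itemize}
\end{cor}

\subsection{Notation and conventions}
\begin{itemize}
\item A \emph{variety} is an integral separated scheme of finite type over $k$. A line bundle on a proper variety is \emph{nef} (resp.\ \emph{numerically trivial}) if its degree on every curve is nonnegative (resp.\ zero). We often write line bundles additively.
\item For a smooth proper variety $X$, we write $a_X\colon X\to\Alb(X)$ for the Albanese morphism. The abelian variety $\Alb(X)$ is dual to $\Pic^0(X)_{\rm red}$, and its dimension is denoted by $q(X)$.
\item We write $\varpi$ for a uniformizer of $R$ and $\bK$ for its fraction field. Formal schemes over $R$ are $\varpi$-adic, separated and topologically of finite type. For a formal scheme $\fX$, we denote by $\fX_n$ its reduction modulo $\varpi^n$, by $\fX_k=\fX_1$ its special fiber, and by $\fX_\eta$ its rigid generic fiber.
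\end{itemize}

\section{Preparations}

\subsection{Slope filtrations and the Frobenius trace}\label{sec:slopes}
Let $C$ be a smooth projective curve over $k$, and let $\Omega$ be an algebraic closure of $k(C)$. Let $\cE$ be a vector bundle on $C$. By \cite[Theorem~2.7]{Lan04}, the Harder--Narasimhan filtration of some Frobenius pullback of $\cE$ has strongly semistable quotients. It remains the Harder--Narasimhan filtration on every further finite cover. Dividing the slopes by the degree of the cover, we get a decreasing filtration $(E^{\ge a})_{a\in\mathbb R}$ of $E=\cE\otimes\Omega$ with finitely many jumps.

Homomorphisms of vector bundles respect these filtrations. Tensor products of strongly semistable bundles are strongly semistable \cite{RR84}, so $E^{\ge a}\otimes E'^{\ge b}\subseteq(E\otimes E')^{\ge a+b}$.

Let $X$ be a smooth proper variety. For a line bundle $\cL$ on $X\times C$, we give
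\[
\Gamma(\cL):=H^0(X_\Omega,\cL)=\pr_{2*}\cL\otimes\Omega
\]
the filtration just defined.

\begin{lem}\label{lem:slopes}
Let $\cL,\cL'$ be line bundles on $X\times C$.
\begin{itemize}
\item[\rm(1)] We have $\Gamma(\cL)^{\ge a}\cdot\Gamma(\cL')^{\ge b}\subseteq\Gamma(\cL+\cL')^{\ge a+b}$.
\item[\rm(2)] If $\cL$ is pulled back from $X$, then $\Gamma(\cL)=\Gamma(\cL)^{\ge0}$.
\item[\rm(3)] The trace $\Tr^e$ of the $e$-th Frobenius of $X_\Omega$ maps $\Gamma(p^e\cL-(p^e-1)K_X)^{\ge a}$ into $\Gamma(\cL)^{\ge a/p^e}$.
\end{itemize}
\end{lem}

\begin{proof}
Assertions (1) and (2) follow from the definition. For (3), put $Z=X\times C$ and factor $F_Z^e$ as
\[
Z\xrightarrow{F^e_{Z/C}}Z\times_{C,F_C^e}C\xrightarrow{w}Z.
\]
Twist the relative trace $F^e_{Z/C*}\omega_{Z/C}\to w^*\omega_{Z/C}$ by $w^*(\cL-K_X)$ and push it down to $C$. This gives a homomorphism of vector bundles
\[
\pr_{2*}\bigl(p^e\cL-(p^e-1)K_X\bigr)\longrightarrow F_C^{e*}\pr_{2*}\cL .
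\]
Over $\Omega$, it is $\Tr^e$ followed by the bijection $\Gamma(\cL)\to\Gamma(\cL)\otimes_{\Omega,F^e}\Omega$, $v\mapsto v\otimes1$. This bijection multiplies slopes by $p^e$.
\end{proof}

\begin{lem}\label{lem:constant}
Let $\bigoplus_{n\ge0}\cU_n$ be a graded $\cO_C$-algebra generated by $\cU_1$. Assume that there is an integer $b$ such that each $\cU_n$ is a strongly semistable bundle of slope $nb$. Then the algebra becomes constant after pullback to some smooth curve $T$ dominating $C$.
\end{lem}

\begin{proof}
We may twist $\cU_n$ by the $n$-th power of a line bundle of degree $-b$, since that bundle is trivial on an open subset of $C$. So assume $b=0$.

Strongly semistable bundles of degree zero form a neutral Tannakian category \cite{BPS06}. All the $\cU_n$ lie in the Tannakian subcategory generated by $\cU_1$, whose Tannaka group is of finite type. Fix $c\in C(k)$. On this subcategory, the tensor isomorphisms between the functors $\cE\mapsto\cE$ and $\cE\mapsto\cE|_c\otimes\cO_C$ are represented by a torsor over $C$ under that group \cite[Theorem~3.2]{DM82}. Take for $T$ a smooth curve that maps to the torsor and dominates $C$.
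\end{proof}

\subsection{Vanishing and regularity}\label{sec:fujita}
Let $\cG$ be a coherent sheaf on a projective variety over an algebraically closed field, and let $H$ be ample. We use two standard facts.
\begin{itemize}
\item (Fujita \cite{Fuj83}.) There is an integer $n_1$ such that $H^i(\cG(nH+N))=0$ for all $i>0$, all $n\ge n_1$ and all nef line bundles $N$.
\item (Castelnuovo--Mumford.) Suppose that $H$ is very ample and that $\cG$ is \emph{regular for $H$}, meaning that $H^i(\cG(-iH))=0$ for all $i>0$. Then $\cG$ is globally generated, and $H^0(\cG(nH))=H^0(\cG)\cdot H^0(nH)$ for all $n\ge0$.
\end{itemize}
In particular, for $n\gg0$, the bundle $nH+N$ is very ample for every nef $N$.

\subsection{Automorphism groups}
Let $X$ be a smooth proper variety. Its automorphism functor is a group scheme locally of finite type \cite{MO67}. Put $G=\Aut^0(X)_{\rm red}$, and let $G_{\rm aff}$ be its largest smooth connected affine subgroup. By Chevalley's theorem, $G/G_{\rm aff}$ is an abelian variety. The group $G$ acts on $\Alb(X)$ by translations, which gives a homomorphism $G\to\Alb(X)$.

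\begin{prop}\label{prop:groups}
\begin{itemize}
\item[\rm(1)] The induced homomorphism $G/G_{\rm aff}\to\Alb(X)$ has finite kernel.
\item[\rm(2)] There is a semi-abelian subgroup $S\subseteq G$ with $\cO(S)=k$ and $G=G_{\rm aff}\cdot S$.
\item[\rm(3)] If $K_X\equiv0$, then $G$ is an abelian variety.
\end{itemize}
\end{prop}

\begin{proof}
Assertion (1) is the theorem of Nishi and Matsumura \cite{Mat63}; see also \cite{Bri10}. Assertion (2) is Rosenlicht's decomposition, together with the fact that anti-affine groups in characteristic $p$ are semi-abelian \cite{Bri09}.

If $G_{\rm aff}$ is nontrivial, there is a birational map $\mathbb P^1\times Y\dashrightarrow X$ with $Y$ smooth \cite{Mat63}. Since $X$ is proper, the map is defined along a general line $\mathbb P^1\times\{y\}$. Its Jacobian shows that $K_X$ has degree at most $-2$ on that line. This proves (3).
\end{proof}

\subsection{Formal group schemes}\label{sec:formalgroups}
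Let $\fX$ be a smooth proper formal scheme with connected special fiber $X$. Since $k$ is algebraically closed, we can fix a point $x_0\in\fX(R)$.

By \cite{Art69}, the automorphism functor and the Picard functor of $\fX_n$ are algebraic spaces locally of finite type over $R/\varpi^n$. They are schemes, because their reductions modulo $\varpi$ are schemes. Their identity components are of finite type and are compatible as $n$ varies. They define formal group schemes $\Aut^0(\fX)$ and $\Pic^0(\fX)$, with special fibers $\Aut^0(X)$ and $\Pic^0(X)$. These formal groups need not be flat, so we replace them by smooth ones.

\begin{lem}\label{lem:neron}
Let $\fH$ be a formal group scheme over $R$. There are a smooth formal group scheme $\fH'$ with connected special fiber and a homomorphism $\fH'\to\fH$ with the following properties.
\begin{itemize}
\item[\rm(1)] The map $\fH'_\eta\to\fH_\eta$ is an immersion, and it is open if $\operatorname{char}\bK=0$.
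\item[\rm(2)] The subgroup $\fH'(R)$ has finite index in $\fH(R)$.
\item[\rm(3)] We have $\dim\fH'_k\le\dim\fH_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Z$ be the reduced Zariski closure of $\fH(R)=\fH_\eta(\bK)$ in $\fH_\eta$. Its formation commutes with finite extensions of $\bK$. So $Z$ is a geometrically reduced subgroup, and hence it is smooth. If $\operatorname{char}\bK=0$, then $\fH_\eta$ is smooth, its rational points are Zariski dense in its identity component, and $Z$ is open.

A smooth quasi-compact rigid group has a quasi-compact formal N\'eron model \cite[Theorem~1.2]{BS95}. Thus there is a smooth formal group scheme $\fN$ such that $\fN_\eta$ is an open subgroup of $Z$ and $\fN(R)=Z(\bK)=\fH(R)$.

By Raynaud's theorem, the map $\fN_\eta\to\fH_\eta$ extends to an admissible blow-up of $\fN$. An open ideal on $\fN$ is generated by a power of $\varpi$ near each generic point of $\fN_k$. So the map extends to a dense open formal subscheme of $\fN$. The translates of this subscheme by $\fN(R)$ cover $\fN$. The translated extensions agree on generic fibers, so they glue to a homomorphism $\fN\to\fH$.

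Let $\fH'$ be the identity component of $\fN$. Then (1) and (2) hold, and $\dim\fH'_k=\dim Z\le\dim\fH_\eta\le\dim\fH_k$.
\end{proof}

\section{Constructions of automorphisms}

\subsection{Automorphisms of the special fiber}
For projective varieties, the next theorem is contained in the work of Fan and Zhang \cite{FZ26}. Our proof does not rely on the projective case.

\begin{thm}\label{thm:aut}
Let $X$ be a smooth proper variety with $-K_X$ nef, and let $G=\Aut^0(X)_{\rm red}$. Then $G\to\Alb(X)$ is surjective.
\end{thm}

\begin{proof}
Put $d=\dim X$ and $B=\Pic^0(X)_{\rm red}$. We may assume $B\ne0$. Choose a smooth projective curve $C\subseteq B$ that lies in no translate of a proper abelian subvariety, for example a complete intersection of very ample divisors. Let $P$ be the restriction to $X\times C$ of the normalized Poincar\'e bundle. We use the notation of Section~\ref{sec:slopes}, and we also write $P$ for the pullbacks of $P$.

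By Chow's lemma, there is a birational morphism $\pi\colon X'\to X$ with $X'$ normal and projective. It is an isomorphism over an open set $X^\circ\subseteq X$ whose complement has codimension at least two. By Section~\ref{sec:fujita}, we can choose an effective Cartier divisor $H$ on $X'$, with no exceptional component, such that $H+N$ is very ample for every nef line bundle $N$ on $X'_\Omega$. Put
\[
L=\pi_*H,\qquad H_P=H+P,\qquad L_P=L+P,\qquad \cG=\cO_{X'}(K_{X'}-\pi^*K_X).
\]
Then $\pi^*L=H+E$ with $E$ effective and exceptional, and $\cO_{X'}\subseteq\cG$.

Over $X^\circ$ we have $H=L$ and $\cG=\cO$. By restricting to $X^\circ_\Omega$ and extending, we regard sections on $X'_\Omega$ as sections on $X_\Omega$. In particular,
\[
V_m:=H^0(X'_\Omega,mH_P)\ \subseteq\ W_m:=\Gamma(mL_P).
\]
All slopes below are measured in the spaces $\Gamma(\cdot)$ attached to $X$. Define
\[
\mu=\sup\{b/m\mid m\ge1,\ W_m^{\ge b}\ne0\},\qquad
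a_m=\max\{b\mid V_m\subseteq W_m^{\ge b}\}.
\]
Evaluation at finitely many points of $X(k)$ embeds $\cW_m:=\pr_{2*}(mL_P)$ into a direct sum of line bundles of degree zero. Hence $a_m/m\le\mu\le0$.

By regularity, there is an $m_0$ such that $V_mV_{m'}=V_{m+m'}$ for $m,m'\ge m_0$. Then $a_{m+m'}\ge a_m+a_{m'}$ by Lemma~\ref{lem:slopes}(1). Fekete's lemma gives
\begin{equation}\label{eq:fekete}
a:=\lim_{m\to\infty}\frac{a_m}m=\sup_{m\ge m_0}\frac{a_m}m\le\mu .
\end{equation}

\medskip
{\bf Step 1.} {\it There are constants $n_0$ and $c$ such that, for all $n>n_0$ and $j\ge0$,}
\begin{equation}\label{eq:step1}
H^0\bigl(X'_\Omega,\cG(nH_P-j\pi^*K_X)\bigr)\subseteq\Gamma(nL_P-jK_X)^{\ge a_{n-n_0}-c}.
\end{equation}

Choose $n_0$ so that $\cG((n_0-1-d)H+N)$ has no higher cohomology for any nef $N$ on $X'_\Omega$. Recall that $-\pi^*K_X$ is nef and that $P$ is numerically trivial on $X'_\Omega$. Hence $\cG((n_0-1)H-j\pi^*K_X)$ is regular for $H+n_0P$, and $\cG(n_0H_P-j\pi^*K_X)$ is regular for $H_P$. So the left side of \eqref{eq:step1} equals
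\[
H^0\bigl(\cG((n_0-1)H-j\pi^*K_X)\bigr)\cdot H^0(H+n_0P)\cdot V_{n-n_0}.
\]
The first factor has slope at least $0$ by Lemma~\ref{lem:slopes}(2). The second does not depend on $n$ or $j$, so it has slope at least $-c$ for some $c$. The third has slope at least $a_{n-n_0}$. Now apply Lemma~\ref{lem:slopes}(1).

\medskip
{\bf Step 2.} {\it There is an integer $M>0$ such that $V_M\subseteq W_M^{\ge M\mu}$.}

\smallskip
Let $m\ge0$ and $0\ne s\in W_m^{\ge b}$. We claim that there are a power $Q>1$ of $p$ and an integer $M\ge m_0$ such that
\begin{equation}\label{eq:gain}
a_M\ \ge\ Ma+\frac{b-ma}{Q-1}.
\end{equation}

Since $X_\Omega$ is smooth, we can choose $Q=p^e$ so that the map
\[
F^e_*\cO_{X_\Omega}\bigl(-mL_P-(Q-1)K_X\bigr)\to\cO_{X_\Omega},\qquad u\mapsto\Tr^e(su),
\]
is surjective. Put $N=-\pi^*(mL_P+(Q-1)K_X)$. The Frobenius trace preserves the canonical sheaf of $X'_\Omega$. So the same formula defines a map $\psi\colon F^e_*(\cG(N))\to\cG$ on $X'_\Omega$.

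Define coherent subsheaves of $\cG$ by $\cJ_0=\cO_{X'_\Omega}$ and $\cJ_{i+1}=\psi(F^e_*(\cJ_i(N)))$. Pulling back local preimages of $1$ from $X_\Omega$ shows that $\cJ_0\subseteq\cJ_1$. Hence the sequence increases, and it stabilizes at a sheaf $\cJ$ with $\cO\subseteq\cJ\subseteq\cG$. We obtain an exact sequence
\begin{equation}\label{eq:ses}
0\to\mathcal K\to F^e_*(\cJ(N))\xrightarrow{\psi}\cJ\to0 .
\end{equation}

Take $M\ge m_0$ so large that
\begin{itemize}
\item $M>m/(Q-1)$;
\item $(Q-1)MH+N$ is nef; and
\item $H^1(\mathcal K(MH+N'))=0$ for every nef $N'$.
\end{itemize}
Put $r_i=(Q^i-1)/(Q-1)$ and $D_i=Q^iMH_P+r_iN$. Then
\[
D_{i+1}=QD_i+N,\qquad D_i\equiv MH+r_i\bigl((Q-1)MH+N\bigr).
\]
Twisting \eqref{eq:ses} by $D_i$ shows that $H^0(\cJ(D_{i+1}))\to H^0(\cJ(D_i))$ is surjective. By composition, every element of $V_M\subseteq H^0(\cJ(D_0))$ has the form $\Tr^{ie}(s^{r_i}u)$ with $u\in H^0(\cJ(D_i))$.

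Put $n_i=Q^iM-r_im$, which tends to infinity. We have
\[
D_i=n_iH_P-(Q^i-1)\pi^*K_X-r_imE .
\]
As $E$ is effective, Step~1 applies to $u$ for $i\gg0$. By Lemma~\ref{lem:slopes}(1) and (3),
\[
a_M\ge\frac{r_ib+a_{n_i-n_0}-c}{Q^i}.
\]
Letting $i\to\infty$ proves \eqref{eq:gain}.

By \eqref{eq:fekete} we have $a_M\le Ma$, so \eqref{eq:gain} forces $b\le ma$. Since $s$ was arbitrary, $\mu=a$. Finally, apply \eqref{eq:gain} to $s=1$ with $m=b=0$. This gives an $M$ with $a_M\ge M\mu$.

\medskip
{\bf Step 3.} {\it There are a smooth curve $T$ dominating $C$, a projective variety $Y\subseteq\mathbb P^r$ and an open immersion $\Phi\colon X^\circ\times T\to Y\times T$ over $T$ such that}
\begin{equation}\label{eq:pullback}
\Phi_t^*\cO_Y(1)\cong M(L+P_t)|_{X^\circ}\qquad\text{\it for all }t\in T(k).
\end{equation}

We may replace $C$ by a finite cover, which rescales all slopes by the same factor. We can then assume that $M\mu$ is an integer and that $W_M^{\ge M\mu}$ is the geometric generic fiber of a strongly semistable subbundle $\cU\subseteq\cW_M$ of slope $M\mu$.

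Let $\cU_n$ be the image of $\Sym^n\cU$ in $\cW_{nM}$. Its slopes are at least $nM\mu$, because it is a quotient of $\cU^{\otimes n}$. They are at most $nM\mu$ by the definition of $\mu$. So $\cU_n$ is strongly semistable of slope $nM\mu$. By Lemma~\ref{lem:constant}, the algebra $\bigoplus\cU_n$ becomes constant over some curve $T$.

Therefore $\cU$ defines a rational map $\Phi\colon X\times T\dashrightarrow\mathbb P^r\times T$ whose image has closure $Y\times T$ for a variety $Y$. By Step~2, $\cU\otimes\Omega$ contains the very ample system $V_M$. So $\cU$ generates $ML_P$ on $X^\circ_\Omega$, and $\Phi$ is an immersion there. After shrinking $T$, both statements hold on $X^\circ\times T$. This immersion has dense image in $Y\times T$, so it is open.

\medskip
{\bf Step 4.} {\it We construct automorphisms of $X$ and conclude.}

\smallskip
Fix $t_0\in T(k)$ and consider the rational map
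\[
h\colon X\times T\dashrightarrow X,\qquad h(x,t)=\Phi_{t_0}^{-1}(\Phi_t(x)).
\]
Since $\Phi_{t_0}(X^\circ)$ is open in $Y$, the map $h$ is defined along $X^\circ\times\{t_0\}$, and it restricts to the identity there.

Let $U\subseteq X$ be an affine open subset and let $v\in\cO(U)$. The polar divisor of $h^*v$ is Cartier, because $X\times T$ is smooth. So its intersection with $U\times\{t_0\}$ is either empty or of codimension at most one in $U$. This intersection misses $X^\circ\times\{t_0\}$, hence it is empty. Applying this to generators of $\cO(U)$, we see that $h$ is defined along $U\times\{t_0\}$, and thus along all of $X\times\{t_0\}$.

As $X$ is proper, after shrinking $T$ the map $h$ is a family of automorphisms with $h_{t_0}=\mathrm{id}$. Thus $h_t\in G(k)$. The equality $\Phi_{t_0}\circ h_t=\Phi_t$ holds on $X^\circ\cap h_t^{-1}(X^\circ)$, whose complement has codimension at least two. By \eqref{eq:pullback},
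\[
h_t^*\bigl(M(L+P_{t_0})\bigr)\cong M(L+P_t).
\]

The connected group $G$ acts trivially on $B$. So $\lambda(g)=g^*L-L$ defines a homomorphism $\lambda\colon G\to B$, and $M\lambda(h_t)=M(P_t-P_{t_0})$. By the choice of $C$, the homomorphism $\lambda$ is surjective. Hence $\dim G/G_{\rm aff}\ge\dim B=\dim\Alb(X)$. The theorem follows from Proposition~\ref{prop:groups}(1).
\end{proof}

\subsection{A lifting criterion}

\begin{lem}\label{lem:divisible}
Let $\cdots\to\Gamma_2\to\Gamma_1$ be a sequence of group homomorphisms. Assume that each $\Gamma_{n+1}\to\Gamma_n$ has central kernel killed by $p$, and has normal image with quotient killed by $p$. If $\Gamma_1$ is abelian and $p$-divisible, then $\varprojlim\Gamma_n\to\Gamma_1$ is surjective.
\end{lem}

\begin{proof}
Let $\Lambda$ be the inverse limit of $\Gamma_1$ under multiplication by $p$. It is uniquely $p$-divisible, and the projection $\rho_1\colon\Lambda\to\Gamma_1$ is surjective. It suffices to lift any homomorphism $\rho_n\colon\Lambda\to\Gamma_n$ to $\Gamma_{n+1}$.

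Since $\Lambda$ is $p$-divisible, $\rho_n$ takes values in the image of $\Gamma_{n+1}$. So $\Lambda'=\Lambda\times_{\Gamma_n}\Gamma_{n+1}$ is a central extension of $\Lambda$ by a group $Z$ killed by $p$. The commutator pairing $\Lambda\times\Lambda\to Z$ is biadditive, hence zero. Thus $\Lambda'$ is abelian. The subgroup $p\Lambda'$ maps isomorphically onto $\Lambda$, and this gives the lift.
\end{proof}

\begin{prop}\label{prop:lift}
Let $\fX$ be a smooth proper formal scheme with connected special fiber $X$. Let $S\subseteq\Aut^0(X)$ be as in Proposition~\ref{prop:groups}{\rm(2)}.
\begin{itemize}
\item[\rm(1)] Every point of $\Pic^0(X)(k)$ lifts to $\Pic^0(\fX)(R)$.
\item[\rm(2)] Every point of $S(k)$ lifts to $\Aut^0(\fX)(R)$.
\end{itemize}
\end{prop}

\begin{proof}
The groups $\Pic^0(X)(k)$ and $S(k)$ are abelian and $p$-divisible. We check the other hypotheses of Lemma~\ref{lem:divisible}.

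(1) Let $\Gamma_n\subseteq\Pic(\fX_n)$ be the preimage of $\Pic^0(X)(k)$. The hypotheses follow from the exact sequence
\[
H^1(X,\cO_X)\to\Pic(\fX_{n+1})\to\Pic(\fX_n)\to H^2(X,\cO_X).
\]

(2) Let $\Gamma_n$ be the group of automorphisms of $\fX_n$ over $R/\varpi^n$ whose reduction lies in $S(k)$. Since $\cO(S)=k$, the group $S$ acts trivially on each $H^i(X,T_X)$. So the kernel $H^0(X,T_X)$ of $\Gamma_{n+1}\to\Gamma_n$ is central.

The isomorphism classes of liftings of $\fX_n$ to $R/\varpi^{n+1}$ form a torsor under $H^1(X,T_X)$. The group $\Gamma_n$ acts on this torsor with trivial linear part, that is, through a homomorphism $\Gamma_n\to H^1(X,T_X)$. An automorphism extends to $\fX_{n+1}$ exactly when it fixes the class of $\fX_{n+1}$. So the image of $\Gamma_{n+1}$ is the kernel of this homomorphism.
\end{proof}

\section{Structure theorems}

\subsection{Proper varieties}

\begin{thm}\label{thm:variety}
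Let $X$ be a smooth proper variety with $-K_X$ nef. Put $A=\Alb(X)$, $G=\Aut^0(X)_{\rm red}$ and $F=a_X^{-1}(0)$. Then $a_X$ is flat, $a_{X*}\cO_X=\cO_A$, and $X\times_AG\cong G\times F$. If $K_X\equiv0$, then $G\to A$ is an isogeny of abelian varieties.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:aut}, the homomorphism $G\to A$ is faithfully flat. The map $(g,y)\mapsto(gy,g)$ is an isomorphism $G\times F\to X\times_AG$. So $a_X$ is flat by descent.

Let $X\to A'\to A$ be the Stein factorization. The group $G$ acts on the variety $A'$. Every orbit surjects onto $A$ and is therefore dense, so the action is transitive. The orbits of $G_{\rm aff}$ are connected and lie in the finite fibers of $A'\to A$, so $G_{\rm aff}$ acts trivially. Thus $A'$ is an abelian variety, and $A'=A$ by the universal property of $a_X$.

The last assertion follows from Proposition~\ref{prop:groups}(1) and (3).
\end{proof}

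\subsection{Formal schemes}
Let $\fX$ be a smooth proper formal scheme with connected special fiber $X$. We first construct its Albanese morphism.

Apply Lemma~\ref{lem:neron} to $\Pic^0(\fX)$, and denote the result by $\fP$. By Proposition~\ref{prop:lift}(1), the image of $\fP(k)$ has finite index in $\Pic^0(X)(k)$. So $\fP_k\to\Pic^0(X)_{\rm red}$ is surjective. Since $\dim\fP_k\le q(X)$, it is an isogeny. Hence $\fP$ is a formal abelian scheme of dimension $q(X)$.

Let $\fA$ be the dual of $\fP$. The Poincar\'e bundle on $\fX\times\fP$, rigidified along $x_0$, defines a morphism
\[
f\colon\fX\to\fA,\qquad f(x_0)=0 .
\]
Its reduction is $a_X$ followed by the dual isogeny $\Alb(X)\to\fA_k$. Put $\fF=f^{-1}(0)$. Finally, let $\fG$ be obtained by applying Lemma~\ref{lem:neron} to $\Aut^0(\fX)$.

\begin{thm}\label{thm:formal}
Assume that $-K_X$ is nef.
\begin{itemize}
\item[\rm(A)] There is a faithfully flat homomorphism $\varphi\colon\fG\to\fA$ with $f(gx)=\varphi(g)+f(x)$. The morphism $f$ is flat, and $\fX\times_\fA\fG\cong\fG\times\fF$.
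\item[\rm(B)] If $K_X\equiv0$, then $\varphi$ is an isogeny of formal abelian schemes, and $\fX\cong(\fG\times\fF)/\ker\varphi$.
\end{itemize}
\end{thm}

\begin{proof}
(A) The morphism $\fG\times\fX\to\fA$, $(g,x)\mapsto f(gx)-f(x)$, vanishes over the unit of $\fG$. Apply the rigidity lemma \cite[Proposition~6.1]{MFK94} modulo each $\varpi^n$. It shows that this morphism factors through a morphism $\varphi\colon\fG\to\fA$. The resulting identity $f(gx)=\varphi(g)+f(x)$ implies that $\varphi$ is a homomorphism.

By Proposition~\ref{prop:lift}(2) and Lemma~\ref{lem:neron}(2), the image of $\fG_k$ in $\Aut^0(X)$ contains a subgroup of finite index in $S(k)$. This image is closed and $S$ is connected, so the image contains $S$. By Theorem~\ref{thm:aut} and Proposition~\ref{prop:groups}(2), the group $S$ surjects onto $\Alb(X)$. Hence $\varphi_k$ is surjective, and therefore faithfully flat. Since $\fG$ and $\fA$ are flat over $R$, the fiberwise criterion shows that $\varphi$ is faithfully flat.

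The map $(g,y)\mapsto(gy,g)$ is an isomorphism $\fG\times\fF\to\fX\times_\fA\fG$, with inverse $(x,g)\mapsto(g,g^{-1}x)$. Its target is flat over $\fX$, hence over $R$. So $\fF$ is flat over $R$, and $f$ is flat by descent along $\varphi$.

(B) By Theorem~\ref{thm:variety} and Lemma~\ref{lem:neron}(3), we have $\dim\fG_k\le\dim\Aut^0(X)=q(X)$. So $\varphi_k$ is finite. Thus $\fG$ is proper and $\varphi$ is an isogeny. The projection $\fX\times_\fA\fG\to\fX$ is a torsor under $\ker\varphi$. On $\fG\times\fF$, the action is $h\cdot(g,y)=(gh,h^{-1}y)$.
\end{proof}

\section{$K$-trivial rigid analytic spaces}\label{sec:rigid}

In this section $R$ has characteristic zero.

\subsection{The generic fiber}
The tangent modules of $\Pic^0(\fX)$ and $\Aut^0(\fX)$ along the unit sections are $H^1(\fX,\cO)$ and $H^0(\fX,T)$. So Lemma~\ref{lem:neron}(1) gives
\begin{equation}\label{eq:lie}
\operatorname{Lie}\fP_\eta=H^1(\fX_\eta,\cO),\qquad \operatorname{Lie}\fG_\eta=H^0(\fX_\eta,T).
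\end{equation}
In particular, $h^1(\fX_\eta,\cO)=q(X)$.

Suppose that $-K_X$ is nef. Then $\varphi_\eta$ is a faithfully flat homomorphism in characteristic zero, so it is smooth. By Theorem~\ref{thm:formal}(A), the space $\fG_\eta\times\fF_\eta$ is smooth over $\fX_\eta$. It follows that $\fF_\eta$ and $f_\eta$ are smooth.

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
(1) Take $A'=\fG_\eta$ and $F=\fF_\eta$. The isogeny $\varphi_\eta$ is \'etale, so the claim follows from Theorem~\ref{thm:formal}(B).

(2) By \eqref{eq:lie}, $h^0(\fX_\eta,T)=\dim A'=h^1(\fX_\eta,\cO)$. The differential of $f_\eta$ sends a vector field $v\in\operatorname{Lie}\fG_\eta$ to the invariant vector field $d\varphi_\eta(v)$. Since $\varphi_\eta$ is \'etale, a nonzero $v$ vanishes nowhere. If the canonical bundle is trivial, then $\Omega^{d-1}\cong T$, and $h^{d-1}(\cO)=h^1(\cO)$ by Serre duality.

(3) Suppose that $h^1(\fX_\eta,\cO)=0$. By Riemann--Roch on $X$,
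\[
\chi(\fX_\eta,\cO)=\chi(X,\cO_X)=c_1(X)c_2(X)/24=0.
\]
So $h^0(\fX_\eta,\omega)=1+h^2(\fX_\eta,\cO)>0$. Choose a section of $\omega_{\fX/R}$ that is not divisible by $\varpi$. It vanishes nowhere, since $K_X\equiv0$. Hence $\omega_{\fX/R}$ is trivial and $h^2(\fX_\eta,\cO)=0$. In particular, $H^2(\fX,\cO)$ is killed by a power of $p$.

For $n\gg0$, the logarithm identifies $1+\varpi^n\cO_\fX$ with $\varpi^n\cO_\fX\cong\cO_\fX$. This gives an exact sequence
\[
\Pic(\fX)\to\Pic(\fX_n)\to H^2(\fX,\cO).
\]
A $p$-power of an ample line bundle on $X$ lifts to $\fX_n$, and a further $p$-power lifts to $\fX$. By Grothendieck's algebraization theorem, $\fX$ is projective.
\end{proof}

\subsection{Examples}
The first example shows that Corollary~\ref{cor:rigid} covers spaces that cannot be reached by deforming projective varieties of characteristic zero.

\begin{examp}\label{ex:rigid}
Let $p\equiv2$ or $3\pmod5$. Petrov \cite[Section~3]{Pet21} constructs a formal abelian surface $\mathfrak S$ over $W(k)$ with an action of $\mathbb Z/5$, such that $H^0(\mathfrak S,\Omega^1)\cong\chi\oplus\chi^{-1}$ for a nontrivial character $\chi$. Let $\mathbb Z/5$ act on a formal elliptic curve $\mathfrak E$ through translation by a point of order five. Then
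\[
\fX=(\mathfrak E\times\mathfrak S)/(\mathbb Z/5)
\]
is a smooth formal threefold with trivial canonical bundle and projective special fiber $X$.

No lifting of $X$ to a complete discrete valuation ring of characteristic zero is projective. Indeed, the \'etale cover $\mathfrak E_k\times\mathfrak S_k\to X$ would lift as well. We would obtain an abelian threefold in characteristic zero on whose $1$-forms $\mathbb Z/5$ acts by $1\oplus\chi\oplus\chi^{-1}$. By Hodge symmetry, a generator would have trace $2(1+\zeta+\zeta^{-1})$ on $H^1$, for a primitive fifth root of unity $\zeta$. This is impossible, because the trace is an integer.
\end{examp}

\begin{examp}
Some hypothesis on the reduction is necessary. Let $L$ be a line bundle of nonzero degree on an elliptic curve $E$ over $\bK$, and let $L^\times$ be the associated $\mathbb G_m$-torsor. The quotient $Z=(L^\times)^{\rm an}/\varpi^{\mathbb Z}$ is the analogue of a primary Kodaira surface. It is a torsor over $E$ under a Tate curve, so it is smooth and proper, and $h^1(Z,\cO)=2$.

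The sheaf $\Omega^1_Z$ is an extension of $\cO_Z$ by $\cO_Z$. Its class is the pullback of $c_1(L)$, which is nonzero. So $\omega_Z$ is trivial and $h^0(Z,T)=h^0(Z,\Omega^1)=1$. Thus Corollary~\ref{cor:rigid}(2) fails for $Z$.
\end{examp}

\begin{examp}
In Theorem~\ref{thm:formal}(A), an isogeny does not suffice in general. Let $\fA$ be a formal abelian scheme, let $P\in\Pic^0(\fA)(R)$ have infinite order, and put $\fX=\mathbb P(\cO\oplus P)$. The special fiber has nef anticanonical divisor. The pullback of $P$ by any isogeny is nontrivial, so no isogeny turns $\fX\to\fA$ into a product.
\end{examp}

\end{document}
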